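\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\hgt}{ht}

\title{Words of Linear Complexity and Morphic Words:\\ Repetitions and Approximation by Algebraic Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\xi$ be an irrational real number whose base-$b$ expansion contains at most $\kappa n$ distinct
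blocks of length $n$, for all large $n$. We prove that $|\xi-\theta|>H(\theta)^{-500\kappa d^2}$ for
every algebraic number $\theta$ of degree $d\ge2$ and sufficiently large height. As a result,
Mahler's exponents satisfy $w_d(\xi)\le\max\{w_1(\xi),501\kappa d^2\}$. The earlier bounds for this
class of numbers came from the Subspace Theorem and grow faster than every power of $d$. We also
obtain a quadratic bound for morphic numbers of exponential growth, whatever their complexity, and
a bound of order $d\log d$ for lacunary series. The proofs do not use the Subspace Theorem. They
turn a sequence of exceptionally good approximations into an algebraic function, which can then be
differentiated.
\end{abstract}

\section{Introduction}\label{sect:intro}

For a real number $\xi$ and a positive integer $d$, Mahler's exponent $w_d(\xi)$ is the supremum of
those $w$ for which
$$
0<|P(\xi)|<H(P)^{-w}
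$$
holds for infinitely many integer polynomials $P$ of degree at most $d$. Here $H(P)$ is the largest
absolute value of a coefficient of $P$. The number $w_1(\xi)+1$ is the irrationality exponent of
$\xi$, and $\xi$ is a \emph{Liouville number} if it is infinite.

Every transcendental $\xi$ satisfies $w_d(\xi)\ge d$, with equality for almost all $\xi$. It is an
\emph{$S$-number} if $w_d(\xi)=O(d)$, a \emph{$U$-number} if some $w_d(\xi)$ is infinite, and a
\emph{$T$-number} otherwise; see \cite{Bug04}. When a number is given by its digits, one would like
to control these exponents by combinatorial means. Bugeaud, Krieger and Shallit \cite{BKS} studied
this question for $d=1$ and for automatic and morphic expansions. They showed that the exponent of
approximation by truncations of the expansion is rational in the first case and algebraic in the
second. They deduced the same for the irrationality exponent when the number lies in the class
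$\mathcal C$ of series $\sum_j b^{-n_j}$ with $n_{j+1}\ge2n_j$. Here we consider all degrees $d\ge2$.

Fix an integer $b\ge2$, and let $p(n,\xi)$ be the number of distinct blocks of length $n$ in the
base-$b$ expansion of $\xi$. We say that $\xi$ has \emph{linear complexity} if $p(n,\xi)=O(n)$.
Examples are the automatic numbers, the Sturmian numbers, and the numbers in $\mathcal C$. Now let
$\sigma$ be a nonerasing morphism on a finite alphabet, with $\sigma(c_0)=c_0u$ for a letter $c_0$ and
a nonempty word $u$. A number is \emph{morphic} if its expansion is the image of the fixed point
$\sigma^\omega(c_0)$ under a letter-to-letter map \cite{AS03}. It has \emph{exponential growth} if
$\sigma$ can be chosen so that $|\sigma^n(c_0)|$ grows exponentially. Such numbers can have quadratic
complexity.

Adamczewski and Bugeaud \cite{AB07} proved that irrational numbers of linear complexity are
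transcendental, and Adamczewski and Cassaigne \cite{AC06} proved that automatic numbers are not
Liouville numbers. Using the quantitative Subspace Theorem, Adamczewski and Bugeaud \cite{AB11} then
showed that every irrational $\xi$ of linear complexity satisfies
\begin{equation}\label{eq:AB}
w_d(\xi)\le\max\bigl\{w_1(\xi),\,(2d)^{c(\log3d)(\log\log3d)}\bigr\}
\end{equation}
for some $c=c(\xi)$. So $\xi$ is a Liouville number, an $S$-number or a $T$-number. Nguyen
\cite{Ngu26} recently extended this trichotomy to further classes of words. For lacunary series, the
quantitative Ridout theorem gives a smaller bound, which is still not polynomial in $d$ \cite{AB10}.
The gap between these bounds and the trivial estimate $w_d(\xi)\ge d$ raises the following question.

\begin{problem}\label{prob:linear}
How fast can $w_d(\xi)$ grow with $d$, if $\xi$ has linear complexity and is not a Liouville number?
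\end{problem}

For automatic numbers, Becker conjectured that the growth is linear. Such numbers are values of
Mahler functions, and the functional equation gives more than \eqref{eq:AB}. Galochkin \cite{Gal80}
obtained a linear bound for equations of order one. In general there is a polynomial bound, whose
degree depends on the system of equations; see Adamczewski and Faverjon \cite{AF25,AF26}. A general
word of linear complexity satisfies no such equation, and there are uncountably many of these words.

We do not answer Problem~\ref{prob:linear} completely. However, Theorem~\ref{thm:linear} below shows
that the growth is at most quadratic, for every number of linear complexity. The same question can
be asked for the two classes studied in \cite{BKS}.

\begin{problem}\label{prob:morphic}
How fast can $w_d(\xi)$ grow with $d$, if $\xi$ is morphic or belongs to $\mathcal C$, and is not a
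Liouville number?
\end{problem}

Theorem~\ref{thm:morphic} gives a quadratic bound for morphic numbers of exponential growth.
Theorem~\ref{thm:lacunary} gives the bound $O(d\log d)$ in the class $\mathcal C$, which is optimal up
to the logarithm.

The paper is organized as follows. Section~\ref{sect:results} contains the statements. In
Section~\ref{sect:forms} we study linear forms in the values of short words. In
Section~\ref{sect:field} we transfer a sequence of good approximations to a function field.
Section~\ref{sect:rep} treats words of linear complexity and morphic words, and
Section~\ref{sect:lac} treats lacunary series.

\section{Exponents of algebraic approximation and block complexity}\label{sect:results}

The height $H(\theta)$ of an algebraic number $\theta$ is that of its minimal polynomial over $\Z$.
We consider only numbers $\xi$ in $(0,1)$, which is no restriction. Our main result is the following.

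\begin{thm}\label{thm:linear}
Let $b\ge2$, $d\ge2$, $\kappa\ge1$ and $n_0\ge1$ be integers. There exists $H_0=H_0(b,d,\kappa,n_0)$
with the following property. If $\xi$ is irrational and $p(n,\xi)\le\kappa n$ for all $n\ge n_0$, then
$$
|\xi-\theta|>H(\theta)^{-500\kappa d^2}
$$
for every algebraic number $\theta$ of degree $d$ with $H(\theta)\ge H_0$.
\end{thm}

The theorem is uniform in $\xi$, and it applies to Liouville numbers as well. The linear dependence
on $\kappa$ cannot be improved; see Remark 1 at the end of the paper.

\begin{thm}\label{thm:morphic}
Let $\xi$ be an irrational morphic number of exponential growth. There exists $C=C(\xi)$ such that,
for each $d\ge2$, all algebraic numbers $\theta$ of degree $d$ and sufficiently large height satisfy
$|\xi-\theta|>H(\theta)^{-Cd^2}$.
\end{thm}

\begin{thm}\label{thm:lacunary}
For every $\eta>1$ there exists $C=C(\eta)$ with the following property. Let
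$\xi=\sum_{j\ge1}c_jb^{-n_j}$, where $1\le c_j\le b-1$ and the positive integers $n_j$ satisfy
$n_{j+1}\ge\eta n_j$. For each $d\ge2$, all algebraic numbers $\theta$ of degree $d$ and sufficiently
large height satisfy $|\xi-\theta|>H(\theta)^{-Cd\log d}$.
\end{thm}

These statements can be phrased in terms of Mahler's exponents.

\begin{cor}\label{cor:exponents}
Let $d\ge2$. In the situations of Theorems~\ref{thm:linear}, \ref{thm:morphic} and
\ref{thm:lacunary}, respectively, we have
$$
w_d(\xi)\le\max\{w_1(\xi),501\kappa d^2\},\quad
w_d(\xi)\le\max\{w_1(\xi),C'd^2\},\quad
w_d(\xi)\le\max\{w_1(\xi),C'd\log d\},
$$
where $C'$ does not depend on $d$.
\end{cor}

\begin{proof}
By Gelfond's inequality for the height of a product, only irreducible polynomials need be considered
in the definition of $w_d$. Those of degree one contribute $w_1(\xi)$. An irreducible $P$ of degree
$d'\ge2$ has a root $\theta$ with $|\xi-\theta|\ll H(P)^{d'-2}|P(\xi)|$. For both facts, see
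\cite[Appendix A]{Bug04}. Now apply the theorems in degree $d'$.
\end{proof}

In particular, for $\xi$ as in Theorem~\ref{thm:linear}, we have $w_d(\xi)=w_1(\xi)$ whenever
$501\kappa d^2\le w_1(\xi)$. Also, a $T$-number for which $w_d/d^2$ is unbounded has linear complexity
in no base. Our method falls short of the following statement.

\medskip
\noindent\textbf{Unproven Assertion.} \emph{An irrational number of linear complexity is a Liouville
number or an $S$-number.}
\medskip

Theorems~\ref{thm:linear} and~\ref{thm:morphic} are proved in Section~\ref{sect:rep}, and
Theorem~\ref{thm:lacunary} in Section~\ref{sect:lac}.

\section{Linear forms in the values of short words}\label{sect:forms}

All three theorems are proved by contradiction. We then have algebraic numbers
$\theta_1,\theta_2,\ldots$ of a fixed degree $d\ge2$, such that $h_\nu=\log_bH(\theta_\nu)$ tends to
infinity. The plan is as follows.
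\begin{enumerate}
\item A prefix of the expansion, of length comparable to $h_\nu$, is built from boundedly many much
shorter words. The values of these words, together with the powers of $b$, generate a field $K$.
\item An auxiliary polynomial shows that $(\theta_\nu)$ is algebraic over $K$.
\item A subfield of $K$ can be viewed as a function field in one variable. Elements that are small as
real numbers are small at the origin of this function field.
\item In the function field, a Wronskian shows that the expansion of an algebraic function cannot
contain a long repetition.
\end{enumerate}
The ingredients have the following origins. Treating sequences of rational numbers as elements of a
function field goes back to Robinson and Roquette \cite{RR75}. Lemma~\ref{lem:forms} adapts the
Pad\'e argument used for values of $G$-functions \cite{CC85}. The auxiliary polynomial of
Lemma~\ref{lem:R} is modelled on Mahler's method, in the form of \cite{LvdP82,AF22}. Wronskians are
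the standard tool for Roth's theorem in function fields \cite{Osg85,Wang96}. The decomposition of a
word along its special factors is classical; see \cite{Fer96}.

Fix a nonprincipal ultrafilter $\mathcal U$ on the indices $\nu$, and identify two sequences that
agree on a member of $\mathcal U$. Sequences of integers, of rational numbers and of complex numbers
then form a ring ${}^*\Z$ and fields ${}^*\Q\subset{}^*\C$. The last field is algebraically closed.
All limits are taken along $\mathcal U$, and any choice among finitely many alternatives may be
assumed independent of $\nu$. We usually omit the index $\nu$.

\begin{defn}
The \emph{size} of $n\in{}^*\Z$ is $\sz n=\lim n_\nu/h_\nu$. For $x\in{}^*\C$ we put
$$
v(x)=\lim\,\bigl(-\log_b|x_\nu|\bigr)/h_\nu\in[-\infty,+\infty].
$$
Let $k$ be the field of all $x\in{}^*\Q$ with $\lim\,(\log H(x_\nu))/h_\nu=0$. For $\gamma\in\R$, let
$\OO_\gamma=k\,b^{-n}$, where $n$ is any element of ${}^*\Z$ of size $\gamma$. Let
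$\OO=\sum_\gamma\OO_\gamma$, and let $\KK$ be the field of fractions of $\OO$.
\end{defn}

We have $v(x+y)\ge\min\{v(x),v(y)\}$, and $v(xy)=v(x)+v(y)$ whenever this sum is defined. The line
$\OO_\gamma$ does not depend on the choice of $n$, and $v=\gamma$ on its nonzero elements. Hence the
sum defining $\OO$ is direct. The \emph{support} of an element of $\OO$ is the finite set of $\gamma$
at which it has a nonzero component. The least element of the support is the value of $v$.

\begin{defn}
An element $x\in{}^*\Q$ has \emph{depth at most $\delta$} if $x\in c\,{}^*\Z$ for some
$c\in\OO_\delta$. It is \emph{$\eps$-small} if it has depth at most $\eps$ and $v(x)\ge0$.
\end{defn}

Finitely many elements of depth at most $\delta$ admit a common $c$. So their sum has depth at most
$\delta$, and bounds for the depth add under multiplication. An element of $\OO$ supported in
$(-\infty,\delta]$ has depth at most $\delta$. Since a nonzero integer has modulus at least one,
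\begin{equation}\label{eq:depth}
v(x)\le\delta\quad\text{if $x\ne0$ has depth at most $\delta$.}
\end{equation}
The \emph{value} of a word of digits $u=u_1\cdots u_n$ is $[u]=\sum_iu_ib^{-i}$. Thus
\begin{equation}\label{eq:concat}
[uu']=[u]+b^{-|u|}[u'],
\end{equation}
and $[u]$ is $\eps$-small if $\sz{|u|}\le\eps$.

The next lemma says that, in linear algebra over $\OO$, the length of a support plays the role of a
number of coefficients.

\begin{lem}\label{lem:count}
Let $f_{ij}\in\KK$ for $1\le i\le r$ and $1\le j\le n$. Let $I_j$ and $I'_i$ be compact intervals with
$\sum_j|I_j|>\sum_i|I'_i|$. Then there are $Q_j\in\OO$, supported in $I_j$ and not all zero, such that
$$
\sum_jf_{ij}Q_j=A_i+E_i\qquad(1\le i\le r),
$$
where $A_i\in\OO$ is supported strictly to the left of $I'_i$, and $v(E_i)>\max I'_i$.
\end{lem}

\begin{proof}
A nonzero element of $\OO$ has the form $c(1-g)$, with $c$ in some $\OO_\gamma$, $g\in\OO$ and $v(g)>0$.
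By the geometric series, every element of $\KK$ can therefore be approximated by elements of $\OO$
arbitrarily well with respect to $v$. So we may assume that all $f_{ij}$ lie in $\OO$.

Their supports generate a group $\Gamma'\cong\Z^a$. Choose a small $\gamma_0>0$ outside $\Q\Gamma'$, and
a large integer $B$. Allow $Q_j$ to have components at those $\gamma'+l\gamma_0\in I_j$ for which
$l\in\Z$ and the coordinates of $\gamma'\in\Gamma'$ are at most $B$ in absolute value. This gives at
least $(2B+1)^a\bigl(\sum|I_j|/\gamma_0-n\bigr)$ unknowns in $k$. Requiring that $\sum_jf_{ij}Q_j$ have
no component in $I'_i$, for all $i$, gives at most $(2B+B_0)^a\bigl(\sum|I'_i|/\gamma_0+r\bigr)$ linear
equations, where $B_0$ depends only on the $f_{ij}$. For small $\gamma_0$ and then large $B$, there are
more unknowns than equations.
\end{proof}

\begin{lem}\label{lem:forms}
Let $y_1,\ldots,y_n$ be $\eps$-small and linearly independent over $\KK$.
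\begin{enumerate}
\item If $c_1,\ldots,c_n\in\KK$ are not all zero, then $v\bigl(\sum c_iy_i\bigr)\le\min_iv(c_i)+(n+1)\eps$.
\item If $y_0$ is $\eps$-small and lies in the $\KK$-span of the $y_i$, then $Qy_0=\sum A_iy_i$ for
some $Q\ne0$ and $A_i$ in $\OO$, all supported in $[-(n+1)\eps,(n+1)\eps]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c_i\in\KK$ and $N>n\eps$. By Lemma~\ref{lem:count} there is $Q\ne0$, supported in $[0,N]$, with
$Qc_i=A_i+E_i$, where $A_i$ is supported in $(-\infty,N)$ and $v(E_i)>N+\eps$.

For the first claim we may assume that $\min v(c_i)=0$. If $v(c_i)=0$ then $v(Qc_i)\le N$, and so
$A_i\ne0$. Hence $\sum A_iy_i\ne0$. This sum has depth at most $N+\eps$, so by \eqref{eq:depth},
$$
v\Bigl(\sum A_iy_i\Bigr)\le N+\eps<v\Bigl(\sum E_iy_i\Bigr).
$$
Therefore $v\bigl(Q\sum c_iy_i\bigr)\le N+\eps$. Use $v(Q)\ge0$, and let $N$ tend to $n\eps$.

For the second claim, write $y_0=\sum c_iy_i$ and take $N=(n+1)\eps$. The first claim gives
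$v(c_i)\ge-N$, so that $v(A_i)\ge-N$. The element $Qy_0-\sum A_iy_i=\sum E_iy_i$ has depth at most
$N+\eps$, and $v$ exceeds $N+\eps$ on it. By \eqref{eq:depth} it is zero.
\end{proof}

\begin{defn}\label{def:tower}
A \emph{tower} is a sequence of finite subsets $Y_1,Y_2,\ldots$ of ${}^*\Q$, of bounded cardinality
and each containing $1$, such that
\begin{itemize}
\item the elements of $Y_m$ are $\eps_m$-small, where $\eps_m>0$ tends to $0$;
\item $Y_m$ is contained in the $\KK$-span of $Y_{m+1}$.
\end{itemize}
An element $f$ has \emph{spread at most $T$} if, for every $m$, we can write $f=\sum_{y\in Y_m}c_yy$
with $c_y\in\OO$ supported in $[0,T]$. Such an $f$ satisfies $v(f)\ge0$.
\end{defn}

The spans of the $Y_m$ increase and have bounded dimension. After discarding finitely many terms we
may assume that they coincide. Then the field $K=\KK(Y_m)$, and the $\KK$-span $V_D$ of the monomials
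of degree at most $D$ in $Y_m$, \emph{do not depend on $m$}. For large $D$, the dimension of $V_D$ is
a polynomial in $D$, whose degree is the transcendence degree $\rho$ of $K$ over $\KK$. On the other
hand, for every $m$ the space $V_D$ has a basis of monomials in $Y_m$, and these are $D\eps_m$-small.
So the degrees we need can be fixed first, and the generators made small afterwards.

\medskip
\noindent\textbf{Notation:} we write $\eps=\eps_m$. The symbol $O(\eps)$ stands for a quantity bounded
in absolute value by $C\eps$, where $C$ depends neither on $m$ nor on the choices made for a given
$m$. We always take $m$ sufficiently large.

\section{From algebraic numbers to algebraic functions}\label{sect:field}

Throughout this section we write $\theta=(\theta_\nu)\in{}^*\C$ and make the following assumption.

\begin{assumption}\label{as:tower}
We are given a tower and an element $x$ of finite spread, with $v(x-\theta)\ge6d$.
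\end{assumption}

\begin{lem}\label{lem:R}
There is an integer $D$, independent of $m$, such that $\theta$ is a simple root of a polynomial $R$
of degree at most $2d$ of the following form. Each coefficient of $R$ is a polynomial of degree at
most $D$ in $Y_m$, whose coefficients lie in $\OO$ and are supported in $[0,3]$.
\end{lem}

\begin{proof}
Choose $D$ with $2d\dim V_{D+2d}\le(2d+1)\dim V_D$. Let $(y^\alpha)$ and $(y^\beta)$ be bases of $V_D$
and $V_{D+2d}$ made of monomials in $Y_m$. We look for
$$
R(X)=\sum_{j=0}^{2d}\sum_\alpha Q_{j\alpha}\,y^\alpha X^j,
$$
with $Q_{j\alpha}\in\OO$ supported in $[0,3]$. By Lemma~\ref{lem:forms}, the coordinates of
$y^\alpha x^j$ in the basis $(y^\beta)$ satisfy $v\ge-O(\eps)>-1/2$. The supports of the unknowns have
total length $3(2d+1)\dim V_D\ge6d\dim V_{D+2d}$. So we can apply Lemma~\ref{lem:count} to the
coordinates of $R(x)$, with all $I'_i$ equal to $[-1/2,6d-1]$. The parts $A_i$ vanish, and we obtain
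$R\ne0$ with $v(R(x))>6d-1$. Since $v\ge0$ on $x$, on $\theta$ and on the coefficients of $R$, it
follows that $v(R(\theta))\ge6d-1$.

The coefficients of $R$ are $(3+D\eps)$-small. Hence $R=cP$, with $c\in\OO_{3+D\eps}$ and
$P\in{}^*\Z[X]$ of height at most $b^{(3+D\eps+o(1))h}$. If $P(\theta)\ne0$, then Liouville's
inequality \cite[Appendix A]{Bug04} gives $|P(\theta)|\gg H(P)^{-d+1}H(\theta)^{-2d}$. This yields
$v(R(\theta))\le d(3+D\eps)+2d<6d-1$, a contradiction. Thus $R(\theta)=0$. Replacing $R$ by one of
its derivatives with respect to $X$ makes the root simple.
\end{proof}

So $\theta$ is algebraic over $K$, of some degree $e$. Since $K\subset{}^*\Q$, we have
$2\le d\le e\le2d$. Fix a multiple $M=\sum_{j\le e}M_jX^j$ of its minimal polynomial whose
coefficients lie in some $V_D$. The polynomial $M$ does not depend on $m$.

For each $m$, choose a transcendence basis $y_1,\ldots,y_\rho\in Y_m$ of $K$ over $\KK$.

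\begin{lem}\label{lem:relations}
\begin{enumerate}
\item Every other $y\in Y_m$ satisfies a nontrivial equation $\Phi_y(y_1,\ldots,y_\rho,y)=0$. Its
degree is bounded independently of $m$, and its coefficients lie in $\OO$ and are supported in
$[-O(\eps),O(\eps)]$.
\item Let $G$ and $G_1$ be nonzero elements of some $V_D$, independent of $m$. Then
$$
\frac G{G_1}=\frac{\sum_\beta c_\beta y^\beta}{\sum_\alpha c'_\alpha y^\alpha},\qquad
\min_\beta v(c_\beta)-\min_\alpha v(c'_\alpha)\ge v(G/G_1)-O(\eps).
$$
Here $c_\beta,c'_\alpha\in\OO$, the $y^\beta$ are monomials in $Y_m$ of degree bounded independently of
$m$, and the $y^\alpha$ are distinct monomials in $y_1,\ldots,y_\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $D_0$ with $\binom{D_0+\rho+1}{\rho+1}>\dim V_{D_0}$. The monomials of degree at most $D_0$ in
$y_1,\ldots,y_\rho,y$ are then linearly dependent over $\KK$. Apply the second part of
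Lemma~\ref{lem:forms} to a minimal dependent subfamily.

For the second claim, choose $D'$ with
$\dim V_{D+D'}-\dim V_{D'}<\binom{D+D'+\rho}{\rho}$. This is possible, because the left side is
eventually a polynomial in $D'$ of degree less than $\rho$, or zero. The subspace $G_1V_{D'}$ of
$V_{D+D'}$ then contains a nonzero polynomial in $y_1,\ldots,y_\rho$, say
$G_1G'=\sum c'_\alpha y^\alpha$. Clearly $\min v(c'_\alpha)\le v(G_1G')$. Write
$GG'=\sum c_\beta y^\beta$ in a monomial basis of $V_{D+D'}$. By Lemma~\ref{lem:forms},
$\min v(c_\beta)\ge v(GG')-O(\eps)$. Finally, clear the denominators of all $c_\beta$ and $c'_\alpha$
simultaneously.
\end{proof}

We now construct the function field. Suppose that we are given, independently of $m$, an element $f$
of finite spread, a real number $T'$, and an element $Z$ that is either zero or lies in $\OO_s$ with
$s>0$, such that
\begin{equation}\label{eq:close}
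v(f-u\theta)\ge T',\qquad\text{where }u=1-Z.
\end{equation}
Put $G=\sum_jM_jf^ju^{e-j}$. It is nonzero, because $M$ has no root in $K$. Let $G_1$ be a coefficient
of $M$ on which $v$ is least. Subtracting $u^eM(\theta)=0$ from $G$, we see that
\begin{equation}\label{eq:G}
v(G/G_1)\ge T'.
\end{equation}

Fix $m$. Consider all the elements of $\OO$ that occur in $R$, in the $\Phi_y$, in expressions for
$f$ and the $M_j$ in terms of $Y_m$, and in the expression for $G/G_1$ given by
Lemma~\ref{lem:relations}. Add $Z$ to this finite list. In Section~\ref{sect:lac} we shall add
finitely many more elements. Let $\Gamma\subset\R$ be a nonzero finitely generated group that
contains all their supports.

Since $\Gamma$ is free, we can choose nonzero $t^\gamma\in\OO_\gamma$, for $\gamma\in\Gamma$, with
$t^{\gamma+\gamma'}=t^\gamma t^{\gamma'}$. Approximating a basis of $\Gamma$ by rational numbers, we
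find a nonzero homomorphism $\lambda:\Gamma\to\Q$ with $|\lambda(\gamma)-\gamma|\le\eps$ on all these
supports. Let $\lambda_0=\lambda(\gamma_0)$ be the positive generator of its image, and put
$$
z=t^{\gamma_0},\qquad k_1=k\bigl(t^\gamma\ (\gamma\in\ker\lambda),\ y_1,\ldots,y_\rho\bigr),\qquad
K_0=k_1(z)(Y_m).
$$
Then $z$ is transcendental over $k_1$, and the listed elements of $\OO$ are Laurent polynomials in $z$
over $k_1$. By Lemma~\ref{lem:relations}, $K_0$ is finite over $k_1(z)$. As $K_0\subset K$, the
polynomial $M$ is irreducible over $K_0$. Let $\theta^{(1)},\ldots,\theta^{(e)}$ be its roots in the
algebraic closure $\Omega$ of $k_1(z)$. The derivation $\partial=z\,d/dz$ extends to $\Omega$, and its
field of constants is the algebraic closure $\bar k_1$ of $k_1$.

We use the usual heights on $\Omega$, scaled by $\lambda_0$. In detail, take a finite Galois extension
$F$ of $k_1(z)$ that contains the elements under consideration. For each place $\pp$ of $F$ trivial
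on $k_1$, let $v_\pp$ extend $\lambda_0$ times the order function of the place of $k_1(z)$ below $\pp$.
Let $n_\pp$ be the degree of that place, times the local degree at $\pp$, divided by $[F:k_1(z)]$.
Then $\sum_\pp n_\pp v_\pp(a)=0$ for $a\ne0$. The weights $n_\pp$ of the places above $z=0$ add up to
$1$, and so do those above $z=\infty$. Put
$$
\hgt(a_0:\cdots:a_n)=-\sum_\pp n_\pp\min_iv_\pp(a_i),\qquad
\hgt_J(a)=\hgt(1:a:\partial a:\cdots:\partial^Ja),\qquad\hgt(a)=\hgt_0(a).
$$
Conjugates have the same height. By Gauss's lemma, the heights of the roots of a polynomial add up to
the height of its vector of coefficients. At a place above $0$ we have $v_\pp(\partial a)\ge v_\pp(a)$,
as one sees from Puiseux expansions. At such a place we also have $|v_\pp(c)-v(c)|\le\eps$ for every
nonzero listed element $c$.

\begin{lem}\label{lem:jets}
Let $a\in\Omega$ be a simple root of $P=\sum_{j\le n}r_jX^j\in\Omega[X]$, and let $J\ge1$. Let
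$\mathbf r$ be the vector of all $\partial^lr_j$ with $l\le J$. Then
$\hgt_J(a)\le2J\bigl(\hgt(\mathbf r)+n\hgt(a)\bigr)$.
\end{lem}

\begin{proof}
Differentiate $P(a)=0$ repeatedly. By induction, for $1\le l\le J$, the product
$P'(a)^{2l-1}\partial^la$ is a polynomial with integer coefficients in $\mathbf r$ and $a$. It is
homogeneous of degree $2l-1$ in $\mathbf r$, and has degree at most $(2l-1)n$ in $a$. So all
coordinates of $P'(a)^{2J-1}(1,a,\ldots,\partial^Ja)$ are such polynomials with $l=J$. Now apply the
ultrametric inequality at each place.
\end{proof}

For a place $\pp$, define
$$
\mu_{\pp,i}=\max\{0,-v_\pp(\theta^{(i)})\},\qquad\mu_\pp=\sum_i\mu_{\pp,i},\qquad
\psi_\pp=\mu_\pp+\sum_{i<j}\bigl(v_\pp(\theta^{(i)}-\theta^{(j)})+\mu_{\pp,i}+\mu_{\pp,j}\bigr).
$$
Every term of the last sum is nonnegative, so $0\le\mu_\pp\le\psi_\pp$.

\begin{prop}\label{prop:transfer}
Let $J\ge1$ be fixed.
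\begin{enumerate}
\item If $g$ has spread at most $T$, and the coefficients of its expression in terms of $Y_m$ are
listed, then $\hgt_J(g)\le T+O(\eps)$.
\item We have
$$
\sum_\pp n_\pp\mu_\pp\le3+O(\eps),\qquad\sum_\pp n_\pp\psi_\pp\le6d+O(\eps),\qquad
\sum_i\hgt_J(\theta^{(i)})\le24Jd+O(\eps).
$$
\item For every place $\pp$ above $0$ there is an index $i(\pp)$ with
$$
v_\pp\bigl(f-u\theta^{(i(\pp))}\bigr)\ge T'-\psi_\pp-O(\eps).
$$
\end{enumerate}
\end{prop}

\begin{proof}
The elements $y_1,\ldots,y_\rho$ are constants. Every other $y\in Y_m$ is a root of a nonzero
polynomial of bounded degree over $k_1[z,z^{-1}]$, in which $z$ occurs only with exponents $l$
satisfying $\lambda_0l=O(\eps)$. After differentiating with respect to the unknown, we may assume that
the root is simple. It follows that $\hgt(y)=O(\eps)$, and then $\hgt_J(y)=O(\eps)$ by
Lemma~\ref{lem:jets}. By the Newton polygon, we also have $v_\pp(y)\ge-O(\eps)$ above $0$.

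Consider polynomials of bounded degree in $Y_m$ whose coefficients are listed and supported in
$[0,T]$. Their derivatives of order at most $J$ are polynomials of bounded degree in the
$\partial^ly$. The coefficients of these are Laurent polynomials in $z$, with $v_\pp\ge-\eps$ above
$0$, $v_\pp\ge-T-\eps$ above $\infty$, and $v_\pp\ge0$ elsewhere. So any vector formed from such
derivatives and $1$ has height at most $T+O(\eps)$. This proves the first claim.

It also shows that the vector $\mathbf r$ attached to $R$ has height at most $3+O(\eps)$. All
$\theta^{(i)}$ are simple roots of $R$, so $\sum n_\pp\mu_\pp=\sum_i\hgt(\theta^{(i)})\le3+O(\eps)$. By the
product formula, $\sum n_\pp\psi_\pp$ is $e$ times this sum. By Lemma~\ref{lem:jets},
$\sum_i\hgt_J(\theta^{(i)})\le2J(e+2d)(3+O(\eps))$. Since $e\le2d$, the second claim follows.

Let $\pp$ lie above $0$, and use the expression for $G/G_1$ from Lemma~\ref{lem:relations}. In the
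numerator, $v_\pp\bigl(\sum c_\beta y^\beta\bigr)\ge\min v(c_\beta)-O(\eps)$. In the denominator there is no
cancellation, since $y_1,\ldots,y_\rho$ are algebraically independent over $\KK$. Hence
$v_\pp\bigl(\sum c'_\alpha y^\alpha\bigr)=\min v_\pp(c'_\alpha)\le\min v(c'_\alpha)+\eps$. With \eqref{eq:G}, this
gives $v_\pp(G/G_1)\ge T'-O(\eps)$.

Now $G=M_e\prod_i(f-u\theta^{(i)})$, and Gauss's lemma gives
$v_\pp(G_1)\ge\min_jv_\pp(M_j)=v_\pp(M_e)-\mu_\pp$. Therefore
$$
\sum_iv_\pp(f-u\theta^{(i)})\ge T'-\mu_\pp-O(\eps).
$$
Let $i(\pp)$ be the index of the largest term on the left. Since $v_\pp(u)=0$, the term of any other
index $i$ is at most $v_\pp(\theta^{(i)}-\theta^{(i(\pp))})$. So the other terms add up to at most
$\psi_\pp-\mu_\pp$, and the third claim follows.
\end{proof}

\section{Repetitions in words of linear complexity and in morphic words}\label{sect:rep}

\begin{prop}\label{prop:wronskian}
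Under Assumption~\ref{as:tower}, let $f$ have spread at most $T$, and let $Z$ be a nonzero element of
$\OO_s$ with $s\ge13d$. Then $v\bigl(f-(1-Z)\theta\bigr)<T+200d^2$.
\end{prop}

\begin{proof}
Suppose not. Then \eqref{eq:close} holds with $T'=T+200d^2$, and we apply
Proposition~\ref{prop:transfer} with $J=4d$. Note that $Z=cz^l$ with $c\in k_1$ and
$\lambda_0l=s+O(\eps)$. Let $\mathcal S$ be the $\bar k_1$-span of the $\theta^{(i)}$. Every element of
$\mathcal S$ satisfies $v_\pp\ge-\mu_\pp$ at all places. There are two cases.

First suppose that $f\notin\mathcal S+Z\mathcal S$. Choose a basis $g_1,\ldots,g_r$ of
$\mathcal S+Z\mathcal S$ among the $\theta^{(i)}$ and the $Z\theta^{(i)}$. Then $r\le2e\le J$, and the
Wronskian $W$ of $g_1,\ldots,g_r,f$ with respect to $\partial$ is nonzero. At each place, $v_\pp(W)$ is
at least the sum, over the columns, of the least valuation of an entry. We add up these bounds with
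the weights $n_\pp$.

The column of $\theta^{(i)}$ contributes at least $-\hgt_J(\theta^{(i)})$. So does the column of
$Z\theta^{(i)}$, by the identity $\partial^j(Z\theta^{(i)})=Z(\partial+l)^j\theta^{(i)}$ and the product
formula for $Z$. Together, the first $r$ columns contribute at least $-48Jd-O(\eps)$. The last column
contributes at least $-T-O(\eps)$ at the places not above $0$. At a place $\pp$ above $0$ we can
replace $f$ by $f-u\theta^{(i(\pp))}$ without changing $W$. All entries of the last column then have
valuation at least $T'-\psi_\pp-O(\eps)$. Altogether,
$$
0=\sum_\pp n_\pp v_\pp(W)\ge-192d^2-T+T'-6d-O(\eps)=8d^2-6d-O(\eps),
$$
which is impossible.

Now suppose that $f=g+Zg'$ with $g,g'\in\mathcal S$. An automorphism $\tau$ of $\Omega$ over $K_0$
preserves $\mathcal S$, and fixes $f$ and $Z$. So $g-\tau g=-Z(g'-\tau g')$. If this were nonzero, $Z$
would be a quotient of two elements of $\mathcal S$, and would have height at most
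$\sum n_\pp\mu_\pp\le3+O(\eps)$. But $\hgt(Z)=s+O(\eps)$. Hence $g\in K_0$, and so
$\prod_i(\theta^{(i)}-g)\ne0$, since $e\ge2$.

We have $\theta^{(i)}-g=(u\theta^{(i)}-f)+Z(\theta^{(i)}+g')$. At a place $\pp$ above $0$, this gives
$$
v_\pp(\theta^{(i(\pp))}-g)\ge\min\{T'-\psi_\pp,\ s-\mu_\pp\}-O(\eps)\ge13d-\psi_\pp-O(\eps).
$$
For all other factors and places we use $v_\pp(\theta^{(i)}-g)\ge-\mu_\pp$. The product formula yields
$0\ge13d-6d-3e-O(\eps)\ge d-O(\eps)$, again a contradiction.
\end{proof}

Let $\xi=(\xi_\nu)$ be a sequence of numbers in $(0,1)$, with expansion $a_1a_2\cdots$. For a position
$i\in{}^*\Z$, write $x_i=[a_1\cdots a_i]$.

\begin{cor}\label{cor:repetition}
Let $0\le i<j$ be positions of finite size, with $\sz{j-i}\ge13d$. Suppose that
$a_{i+1}\cdots a_{i+L}=a_{j+1}\cdots a_{j+L}$, where $\sz L\ge200d^2$. Suppose also that, in some tower,
$x_i$ and $x_j$ have spread at most $\sz i$ and $\sz j$, respectively. Then
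$v(\xi-\theta)<\sz j+200d^2$.
\end{cor}

\begin{proof}
Suppose not. Then Assumption~\ref{as:tower} holds with $x=x_j$. Put $Z=b^{-(j-i)}$ and $f=x_j-Zx_i$, so
that $f$ has spread at most $T=\sz j$. The repetition gives $|(1-Z)\xi-f|\le b^{-j-L}$. Hence
$v\bigl(f-(1-Z)\theta\bigr)\ge T+200d^2$, contrary to Proposition~\ref{prop:wronskian}.
\end{proof}

It remains to construct the towers.

\begin{lem}\label{lem:tower}
Suppose that every $\xi_\nu$ is irrational and satisfies $p(n,\xi_\nu)\le\kappa n$ for all $n\ge n_0$.
Let $0\le i<j$ be positions of finite size. Then there is a tower in which $x_i$ and $x_j$ have spread
at most $\sz i$ and $\sz j$, respectively.
\end{lem}

\begin{proof}
Fix $m$, and put $\ell=\lfloor4^{-m}h\rfloor$. Since $p(2\ell,\xi)\le2\kappa\ell$, there is $n$ with
$\ell\le n<2\ell$ and $p(n+1,\xi)-p(n,\xi)\le2\kappa$. Call a block of length $n$ \emph{special} if it
occurs followed by at least two different digits. There are at most $2\kappa$ special blocks, and they
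have at most $4\kappa$ one-digit extensions in all. A position is a \emph{cut} if a special block ends
there.

If the same block of length $n$ ends at $q$ and at $q'>q$, and none of $q,\ldots,q'-1$ is a cut, then
the expansion is ultimately periodic. So any $p(n,\xi)+1$ consecutive positions from $n$ on contain a
cut. The cuts therefore divide the expansion into \emph{pieces} of length at most
$n+p(n,\xi)\le4\kappa\ell$. A piece that follows a cut is determined by the special block before it
and by its own first digit. Hence there are at most $4\kappa$ distinct pieces besides the initial
one. Divide also at $i$ and at $j$, and discard what follows $j$. This creates at most three new
pieces.

Let $Y_m$ consist of $1$ and the values of the pieces. It has at most $4\kappa+5$ elements, and they are
$4^{1-m}\kappa$-small. We claim that every word $B$ made of consecutive pieces satisfies
\begin{equation}\label{eq:block}
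[B]=\sum_{y\in Y_m}c_yy,\qquad\text{with $c_y\in\OO$ supported in $[0,\sz{|B|}]$.}
\end{equation}
The lemma follows from this claim. Indeed, the integer $n$ decreases as $m$ increases, and a suffix of
a special block is special. So every piece at level $m$ is made of consecutive pieces at level $m+1$.

Call a piece \emph{short} if it lies between two cuts and its length has size zero. The other pieces
occur a bounded number of times. By \eqref{eq:concat}, it suffices to prove \eqref{eq:block} when $B$
consists of short pieces. Let $\delta$ be the greatest length of a short piece, and put
$\pi=2\kappa\delta$. Both have size zero.

Among $2\kappa+1$ consecutive cuts of $B$ there are two, $q<q'$, at which the same special block ends.
Then $a_{q-n+1}\cdots a_{q'}$ has period $q'-q\le\pi$. Let $B'$ be obtained from $B$ by removing its
last $\pi+\delta$ digits. Since $n$ has positive size, it follows that every block of length
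$\lfloor n/2\rfloor$ that ends in $B'$ has a period at most $\pi$. Two consecutive such blocks overlap
in at least $2\pi$ digits, so by the theorem of Fine and Wilf they have the same least period. Thus
$B'$ has a period at most $\pi$, and $B=U^rV$, where $U$ is nonempty and $|U|$ and $|V|$ have size zero.
Finally,
$$
[U^rV]=\frac{[U]}{1-b^{-|U|}}\bigl(1-b^{-r|U|}\bigr)+b^{-r|U|}[V].
$$
Since $[U]$, $[V]$ and $b^{-|U|}$ lie in $k$, this is an element of $\OO$ supported in
$\{0,\sz{r|U|}\}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:linear}}]
If the theorem fails, there are counterexamples $(\xi_\nu,\theta_\nu)$ with $h_\nu\to\infty$. Then
$v(\xi-\theta)\ge500\kappa d^2$. Put $L=\lceil210d^2h\rceil$. Since $p(L,\xi)\le\kappa L$, there are
positions $0\le i<j\le\kappa L$ that are followed by the same block of length $L$.

The word $a_{i+1}\cdots a_{j+L}$ has period $j-i$. If $j-i<13dh$, move $j$ so that $j-i$ is replaced by
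its least multiple that is at least $13dh$, and shorten $L$ so that $j+L$ is unchanged. This moves $j$
by less than $13dh$. In all cases we now have a repetition with
$$
\sz{j-i}\ge13d,\qquad\sz L\ge200d^2,\qquad\sz{j+L}\le210(\kappa+1)d^2.
$$
Lemma~\ref{lem:tower} and Corollary~\ref{cor:repetition} give $v(\xi-\theta)<420\kappa d^2$, a
contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:morphic}}]
Let the expansion of $\xi$ be $\tau(\sigma^\omega(c_0))$, where $\tau$ maps letters to digits and
$\sigma(c_0)=c_0u$. We may assume that every letter occurs in $\sigma^\omega(c_0)$. For each letter $c$
there are $a_c\ge0$ and $\beta_c\ge1$ with $|\sigma^n(c)|\asymp n^{a_c}\beta_c^n$; see \cite{SS78}. The
largest of these orders is that of $\ell_n=|\sigma^n(c_0)|$, and its base $\beta$ exceeds $1$.

Since $\ell_n=1+\sum_{n'<n}|\sigma^{n'}(u)|$ and $\beta>1$, we have $|\sigma^n(u)|\asymp\ell_n$. So each
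factor $\sigma^r(u)$ of $\sigma^\omega(c_0)=c_0\,u\,\sigma(u)\,\sigma^2(u)\cdots$ contains a letter $c$
with $|\sigma^n(c)|\asymp\ell_n$. One such letter occurs twice, and the fixed point has a prefix $UcVc$.

Suppose that we have numbers $\theta_\nu$ of degree $d$, with $h_\nu\to\infty$ and
$v(\xi-\theta)\ge Cd^2$. Let $n=n_\nu$ be least such that $L=|\sigma^n(c)|\ge200d^2h$. Put
$i=|\sigma^n(U)|$ and $j=|\sigma^n(UcV)|$. Both positions are followed by $\tau(\sigma^n(c))$. Moreover,
$j-i\ge L$, and $\sz j\le C_1d^2$ with $C_1$ depending only on $\sigma$.

Let $Y_m$ consist of $1$ and the values of the words $\tau(\sigma^{n-m}(c'))$, for all letters $c'$.
These are $O(d^2\beta^{-m})$-small. For fixed $m$, each word at level $m$ is a concatenation of
boundedly many words at level $m+1$. Likewise, the prefixes of lengths $i$ and $j$ are concatenations
of boundedly many words at level $m$. By \eqref{eq:concat}, the $Y_m$ form a tower as required in
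Corollary~\ref{cor:repetition}. We obtain a contradiction for $C=C_1+200$.
\end{proof}

\section{Lacunary series}\label{sect:lac}

A lacunary series has very few terms in the range that matters. This allows us to replace the
Wronskian by a differential operator of small order.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:lacunary}}]
Put $\omega=Cd\log d$ and $J=\lfloor1+\log\omega/\log\eta\rfloor$. Choose $C=C(\eta)\ge1$ so large that
\begin{equation}\label{eq:omega}
\omega>24Jd+8d\qquad\text{for all }d\ge2.
\end{equation}
Suppose that we have numbers $\theta_\nu$ of degree $d$, with $h_\nu\to\infty$ and
$v(\xi-\theta)\ge\omega$.

For $T>0$, let $S_T$ be the sum of the terms of $\xi$ with $n_j\le Th$. Two such sums differ by
boundedly many terms. Hence the sets $Y_m=\{1,S_{1/m}\}$ form a tower, in which $S_T$ has spread at
most $T$ when $T\ge1$. We have
$$
S_\omega=S_1+Z_1+\cdots+Z_r,\qquad r\le J,
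$$
where $Z_l$ is a nonzero element of $\OO_{\gamma_l}$, and the $\gamma_l\in[1,\omega]$ are distinct.
Assumption~\ref{as:tower} holds with $x=S_\omega$, and \eqref{eq:close} holds with $f=S_\omega$, $u=1$
and $T'=\omega$. We apply the construction of Section~\ref{sect:field}, adding the $Z_l$ and the
coefficients of $S_1$ to the list. Then $Z_l$ is a constant multiple of $z^{s_l}$, where
$\lambda_0s_l=\gamma_l+O(\eps)$. Put
$$
\mathcal L=\prod_{l=1}^r(\partial-s_l),\qquad f_i=\mathcal L(\theta^{(i)}-S_1)=\mathcal L(\theta^{(i)}-S_\omega).
$$
The $f_i$ are conjugate over $K_0$, so either all of them vanish or none does.

Suppose that none vanishes. We bound $v_\pp(f_i)$ from below by means of the second expression when
$\pp$ lies above $0$ and $i=i(\pp)$, and by means of the first expression otherwise. The product
formula for $\prod_if_i$ and Proposition~\ref{prop:transfer} give
$$
0\ge\omega-\sum_\pp n_\pp\psi_\pp-\sum_i\hgt_J(\theta^{(i)})-e\hgt_J(S_1)-O(\eps)
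\ge\omega-24Jd-8d-O(\eps).
$$
This contradicts \eqref{eq:omega}.

Suppose that all $f_i$ vanish. Choose $\pp$ above $0$ with $\psi_\pp\le6d+O(\eps)$, and let $i=i(\pp)$.
The $Z_l$ form a basis of the kernel of $\mathcal L$, so $\theta^{(i)}-S_1=\sum_l\alpha_lZ_l$ with
$\alpha_l\in\bar k_1$. This element has height at most $3/e+1+O(\eps)\le5/2+O(\eps)$. Hence
$\alpha_l=0$ whenever $\gamma_l\ge3$. On the other hand,
$$
v_\pp\Bigl(\sum_l(1-\alpha_l)Z_l\Bigr)=v_\pp(S_\omega-\theta^{(i)})\ge\omega-6d-O(\eps)>4,
$$
and so $\alpha_l=1$ whenever $\gamma_l<3$. Thus $\theta^{(i)}\in K_0$, which contradicts $e\ge2$.
\end{proof}

\noindent\textbf{\emph{Remark 1}}. The exponent in Theorem~\ref{thm:linear} cannot be replaced by
$(\kappa-3)(d-1)$ for any $\kappa\ge4$. Take $b=2$, $r=\kappa-3$ and $t=2^{-n}$, with $n$ large and
coprime to $d$. The polynomial $2^nX^d-2^nX+1$ is irreducible, by its $2$-adic Newton polygon. Its root
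near $0$ is $\theta=\sum_{l\ge0}C_lt^{1+l(d-1)}$, where the $C_l$ are positive integers that do not
depend on $n$. Let
$$
\xi=\sum_{l<r}C_lt^{1+l(d-1)}+\sum_{j\ge0}t^{2^j(1+r(d-1))}.
$$
At most $r(q+O(1))$ blocks of length $q$ meet the digits of the first sum, and there are at most
$2q+1$ other blocks. So $p(q,\xi)\le\kappa q$ for all $q\ge n_0(\kappa,d)$. But
$|\xi-\theta|\ll H(\theta)^{-1-r(d-1)}$, with a constant independent of $n$.\\

\noindent\textbf{\emph{Remark 2}}. The transfer of Section~\ref{sect:field} loses only $O(d)$ in the
exponent. The quadratic term comes entirely from the Wronskian in Proposition~\ref{prop:wronskian},
which has $O(d)$ columns, each of height $O(d)$. A version of that proposition with $O(d)$ in place of
$200d^2$ would prove the Unproven Assertion. Our proofs are by contradiction, and give no value for
$H_0$. They also say nothing about morphic numbers of polynomial growth, such as $\sum_nb^{-n^3}$,
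whose repetitions are too short for Corollary~\ref{cor:repetition}.

\end{document}
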